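# Invariant line fields on the Julia sets of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no polynomial of degree at least two carries an invariant line field on its Julia set. It follows that hyperbolic polynomials are dense among complex polynomials of any given degree. We impose no condition on critical orbits, renormalization combinatorics or neutral cycles, and we use no a priori bounds. The proof combines a count of the critical values of $f^n$ with an analysis of near-identity iterates in Fatou coordinates.

## 1. Introduction

### 1.1. On the Julia sets of polynomials

Let $f$ be a complex polynomial of degree $d\ge2$ with Julia set $J$. An *invariant line field* on $J$ is a measurable Beltrami coefficient $\mu$ such that $f^*\mu=\mu$ almost everywhere, $|\mu|=1$ on a subset of $J$ of positive area, and $\mu=0$ elsewhere. Such a field would deform $f$ without changing anything on the Fatou set. It cannot be excluded on grounds of size, because $J$ may have positive area [BC12].

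The work of Mañé, Sad and Sullivan [MSS83] led to the conjecture that flexible Lattès maps are the only rational maps carrying such a field; see [MS98]. We prove this conjecture for polynomials.

**Theorem A** (No invariant line fields). *No polynomial of degree $d\ge2$ admits an invariant line field on its Julia set.*

A polynomial is *hyperbolic* if every critical orbit converges to an attracting cycle or to infinity. Theorem A settles Fatou's conjecture for polynomials.

**Corollary B** (Density of hyperbolicity). *For every $d\ge2$, hyperbolic polynomials are dense in the space of complex polynomials of degree $d$.*

**Corollary C** (Rigidity). *A quasiconformal conjugacy between two polynomials that is conformal on the Fatou set is affine.*

Earlier results require hypotheses on the critical orbits.

1. *Finitely renormalizable maps without neutral cycles.* Puzzle methods exclude line fields. This is due to Yoccoz in degree two, to Avila, Kahn, Lyubich and Shen [AKLS09] for $z^d+c$, and to Kozlovski and van Strien [KvS09] in general.
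2. *Real maps.* Line fields were excluded by McMullen [McM94] for real quadratic polynomials, and by Shen [Sh03] for real polynomials with real critical points. Density of hyperbolicity on the real line is proved in [GS97, Ly97, KSS07].
3. *Infinitely renormalizable maps with bounds.* McMullen [McM94] excluded line fields for robust quadratic polynomials. The necessary bounds have been obtained for various classes of combinatorics, for example in [K06, DL26, KKL26].
4. *Neutral cycles.* Drach and Yang [DY25] proved rigidity for a class of polynomials with Siegel disks of bounded type.

### 1.2. The near-neutral mechanism

In the remaining cases the small-scale geometry may degenerate, and near-neutral dynamics is the basic example. Lim [L26] proved that the postcritical set of a neutral quadratic polynomial has zero area. Using the pseudo-Siegel bounds of Dudko and Lyubich [DL22], he follows a point down the tower of sector renormalizations. The changes of variables are almost affine at levels where the point is deep, and holes appear at the other levels. His theorem is one of the steps that exclude line fields in the rigidity theorem of [DLL26]. Pseudo-Siegel bounds have since been extended to a class of multicritical polynomials [DLZ26].

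We keep the descent through almost affine levels, but let the line field do the work of the bounds. It forces every level to be almost affine. The descent then never stops, and it produces an open set of bounded orbits. This gives the following lemma.

**Lemma D** (Key Lemma). *Suppose $\mu$ is an invariant line field on $J$. There is $\varepsilon_0>0$ with the following property. If $\mu$ differs from a unimodular constant by at most $\varepsilon_0$ in mean on a disk $D(z,r)$, then $\sup_{D(z,r)}|f^n-\mathrm{id}|>\varepsilon_0r$ for all $n\ge1$.*

### 1.3. Outline of the proof

Near a typical point of its support, $\mu$ is almost constant. Two inverse branches of $f^n$ with images there must differ by an almost affine map. On the other hand, $f^n$ has only $O(n)$ critical values. In Section 2 we show that, unless the images of a small disk pile up on one another, most of them see only a polar set of critical values. The rescaled iterates then converge on the whole plane.

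Piling up means that some iterate is close to the identity. Sections 3 and 4 exclude this by proving Lemma D.

In Section 5 we find that the limits can only be exponentials or cosines. While this regime lasts, the orbit passes critical points at intervals that cannot grow. Following the regime back to its beginning gives a contradiction.

Several ingredients are classical.

- Blowing up a line field is Sullivan's method, developed for rational maps in [McM94].
- Our count is a discrete form of the Gauss–Bonnet bound for a punctured sphere. That bound was used for an area problem by Petersen [P26], following Ye and Buff.
- Section 3 adapts arguments of Denjoy and of Poincaré–Bendixson.
- Section 4 follows Yoccoz's renormalization of near-translations [Y95]. It also uses Wiman–Valiron theory and Fatou's argument that a petal attracts a critical orbit.

### 1.4. Further discussion

The absence of poles enters repeatedly through the maximum principle, and Lattès maps show that it cannot simply be dropped. We do not prove the conjecture for rational maps. Nor do we address the conjectures on area stated in [L26].

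## 2. Counting critical values

### 2.1. Notation

From now on we assume that $\mu$ is an invariant line field on $J$. Let $V_n$ be the set of critical values of $f^n$. Thus $|V_n|\le dn$ and $V_n\cup f(V_n)\subset V_{n+1}$.

*Asymptotics.* Most statements concern sequences of objects. We suppress the index and pass to subsequences freely. The words "bounded" and "eventually" and the symbols $o(1)$ and $\to$ refer to this index. Maps converge locally uniformly, and limits carry a hat. Closed sets converge in the Hausdorff sense on compact subsets of $\mathbb C$. A statement proved for all sequences yields one with uniform thresholds in the usual way.

*Standard tools.* We use Koebe's theorems and basic facts on polar sets [R95]. We also use that holomorphic maps of valence at most $p$ on a domain have non-constant subsequential limits, once they are normalized to vanish at a point and to have maximum modulus one on a small disk about it [H94].

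*Straightening.* A sequence of holomorphic maps $\Phi:U\to\mathbb C$ *straightens* $\mu$ if $\Phi^*\mu$ converges in measure, on compact sets, to a unimodular constant. A *relation* of a non-constant map $F$ is a biholomorphic germ $A$ with $F\circ A=F$. We will often use the following observation.

**(2.1)** *If $\Phi$ straightens $\mu$, the maps $\beta$ are affine, and $\beta\circ f^k\circ\Phi$ has a non-constant limit $\hat F$, then every relation of $\hat F$ has the form $az+b$ with $a$ real.*

Indeed, away from critical points a relation is a limit of germs $\theta$ with $f^k\Phi\theta=f^k\Phi$. These preserve $\Phi^*\mu$, so their limit preserves a constant line field.

### 2.2. A packing estimate

Let $V$ be finite and let $p,h\ge1$ be integers. For a dyadic square $Q$ of side $s$, let $n_{p,h}(Q)$ be the largest number of $2^{-h}s$-separated points of $V$ in the concentric square $Q^*$ of side $2^ps$.

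**Lemma 2.1.** *Summing over dyadic squares of all sizes, $\sum_Q(n_{p,h}(Q)-1)_+\le C_p\,h\,|V|$.*

*Proof.* Let $N(t)$ be the largest size of a $t$-separated subset of $V$. Split the squares of side $s$ into $C_p$ classes, so that within a class the squares $Q^*$ are more than $3s$ apart.

Take a largest $2^{p+2}s$-separated subset of $V$. At most one of its points lies within distance $s$ of a given $Q^*$. For each $Q$ in one class with $n_{p,h}(Q)\ge1$, delete that point and insert the $n_{p,h}(Q)$ separated points of $Q^*$. The result is $2^{-h}s$-separated. So the sum over the class is at most $N(2^{-h}s)-N(2^{p+2}s)$. The sum over $s$ telescopes to at most $(h+p+2)|V|$. ∎

A *box* is a pair $(z,\rho)$. Its *square* is the dyadic square containing $z$ whose side lies in $[\rho,2\rho)$. The *multiplicity* of a family of boxes is the largest number of them with the same square.

**Lemma 2.2.** *Consider a sequence of non-empty finite families of boxes $(z_j,\rho_j)_{j\in I}$ of bounded multiplicity. Let $V^1,V^2,\dots$ be finite sets with $|V^L|=O(|I|)$ for each fixed $L$. Then we can choose $j\in I$ so that, for every $L$, the sets $(V^L-z_j)/\rho_j$ converge to a polar set.*

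*Proof.* Let $n^L_{p,h}(j)$ be the number $n_{p,h}$ for the set $V^L$ and the square of the $j$th box. By Lemma 2.1, its average over $j$ is $O_{p,L}(h)$. So for sufficiently small constants $c_{p,L}>0$ we can choose $j$ with
$$\sum_{p,L,h}c_{p,L}\,\frac{n^L_{p,h}(j)}{(h\log(h+1))^2}\le1 .$$

Let $\Sigma$ be the part of one limit set lying in a fixed disk, and let $N(h)$ be its largest number of $2^{-h}$-separated points. Then $\sum N(h)(h\log(h+1))^{-2}<\infty$. By Cauchy–Schwarz, $\sum1/N(h)=\infty$. Any probability measure $\nu$ on $\Sigma$ satisfies $(\nu\times\nu)\{|z-w|\le2^{1-h}\}\ge1/N(h)$, so its logarithmic energy is infinite. ∎

### 2.3. Continuation of limits

**Proposition 2.3.** *Let $U$ be a bounded convex domain. Let $\Phi:U\to\mathbb C$ straighten $\mu$ and, after affine normalization, converge to a non-constant map $\hat\Phi$. Let $F=\beta\circ f^k\circ\Phi$ with $\beta$ affine. Suppose that $F$ has a non-constant limit near some point of $U$, and that $\beta(V_k)$ converges to a polar set $\Sigma$. Then $F$ converges on all of $U$.*

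*Proof.* Consider the set of points of $U$ near which the sequence $F$ is uniformly bounded, and let $\Omega$ be its component containing the given point. By Vitali's theorem $F\to\hat F$ on $\Omega$. By the maximum principle $\Omega$ is simply connected. Call $z\in U$ *regular* if $\hat\Phi'(z)\neq0$.

*Step 1: boundary values.* Suppose points $z_i\in\Omega$ tend to a regular point $z$, and $\hat F(z_i)\to w\in\mathbb C\setminus\Sigma$. Fix a disk $D$ centered at $w$ whose closed double misses $\Sigma$. For each large $i$, eventually $f^k$ has a univalent inverse branch over $\beta^{-1}(2D)$ passing through $\Phi(z_i)$. Koebe's theorems give two alternatives.

(a) If $\hat F'(z_i)$ is bounded, then $F$ eventually maps a disk about $z_i$, of radius independent of $i$, into $D$. Hence $z\in\Omega$.

(b) If $\hat F'(z_i)\to\infty$, then $\hat F$ has inverse branches $h_i:D\to\Omega$ converging to the constant $z$. We then call $z$ a *limit point*.

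*Step 2: relations continue.* Let $A$ be a relation of $\hat F$ at a point of $\Omega$. It is affine by (2.1). Let $\gamma$ be a path in $\Omega$ starting at that point, with $A(\gamma)\subset U$. Perturb $\gamma$ so that $\hat F(\gamma)$ misses $\Sigma$ and $A(\gamma)$ consists of regular points. Then $A(\gamma)\subset\Omega$, since (a) would apply at a first exit point. So $\hat F\circ A=\hat F$ along $\gamma$.

*Step 3: there is at most one limit point.* Let $z$ be one. For $i$ large compared with $i_0$, the relation $A=h_i\circ h_{i_0}^{-1}$ maps $U$ into a small neighborhood of $z$. By Step 2 and simple connectivity, $A(\Omega)\subset\Omega$ and $\hat F\circ A=\hat F$ on $\Omega$.

A second limit point would give a second such contraction $B$, with a different fixed point. Then $AB-BA$ is a non-zero constant, so $A^mAB=A^mBA+t_m$ with $0\ne t_m\to0$ as $m\to\infty$. Thus translation by $t_m$ is a relation on $A^mBA(\Omega)$.

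Fix $z_0\in\Omega$. The points $A^mBA(z_0)$ can be joined to $z_0$ by paths in $\Omega$ lying in one compact subset of $U$: concatenate images of two fixed paths under powers of $A$. By Step 2, $\hat F(z+t_m)=\hat F(z)$ near $z_0$ for all large $m$. So $\hat F$ is constant, a contradiction.

*Step 4: Radó's argument.* Suppose $\Omega\ne U$. Since $\Omega$ is simply connected, $U\cap\partial\Omega$ has no isolated points, and the complement of $\Omega$ is non-polar near each of its points. Choose a small disk $\Delta\subset U$ centered on $\partial\Omega$, consisting of regular points and containing no limit point.

By Step 1, all cluster values of $\hat F$ at $\Delta\cap\partial\Omega$ lie in $\Sigma\cup\{\infty\}$. Pick $w_0\notin\Sigma$, and shrink $\Delta$ so that $1/(\hat F-w_0)$ is bounded on $\Delta\cap\Omega$. Take a subharmonic function $p\not\equiv-\infty$ on $\mathbb C$ that equals $-\infty$ on the compact polar set $\{1/(w-w_0):w\in\Sigma\cup\{\infty\}\}$. Then $p(1/(\hat F-w_0))$, extended by $-\infty$ on $\Delta\setminus\Omega$, is subharmonic on $\Delta$. So $\Delta\setminus\Omega$ is polar, a contradiction. ∎

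### 2.4. Almost parabolic points

**Lemma 2.4.** *There is $\kappa>0$ with the following property. Let $g=f^q$, and let $D(z,\omega)$ be the largest disk about $z$ on which $g$ is univalent. If $|g(z)-z|\le\kappa\omega$ and $|g'(z)-1|\le\kappa$, then $D(z,\omega/\kappa)$ contains two points of $V_{2q}$ at distance at least $\kappa\omega$.*

*Proof.* Take counterexamples with $\kappa\to0$, normalized so that $z=0$ and $\omega=1$. Then $g\to\hat g$ on the unit disk, with $\hat g(0)=0$ and $\hat g'(0)=1$. The limit of $V_{2q}$ is contained in a single point $a$.

The inverse branches of $g$ converge along every path in $\mathbb C\setminus\{a\}$. In the coordinate $\log(w-a)$ their limit is an entire function. Two of its germs that share a value come from the same branch. So this function is either injective, or periodic and injective on the quotient. It is therefore affine, or of the form $b+c(w-a)^{\pm1/k}$.

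By the maximum principle, $g$ converges on the whole plane and the negative exponent does not occur. Thus $\hat g$ is $a+e^{\lambda z+b}$ or $a+c(z-b)^k$. It is not affine, because $\omega=1$. Hence $a$ is a limit of points of $V_q$. Their images lie in $V_{2q}$, so $\hat g(a)=a$.

This excludes the exponential. In the polynomial case the only critical value is fixed, which is impossible because $\hat g$ has a parabolic fixed point. ∎

## 3. Estimates in flat coordinates

### 3.1. Flat charts

Fix $g=f^q$. A holomorphic map $\Psi$ on a convex domain is *flat* if $\Psi(u+1)=g(\Psi(u))$ whenever $u$ and $u+1$ lie in the domain. A *flat chart* is a univalent flat map. If $\Psi$ is flat, so is $f^n\circ\Psi$.

**Lemma 3.1** (Uniqueness). *Let $\Psi_1,\Psi_2$ be flat on a convex domain containing a pair $u,u+1$. If $f^n\Psi_1=f^n\Psi_2$, then $\Psi_1=\Psi_2$.*

*Proof.* By induction it suffices to treat $n=1$. Then $\Psi_1(u+1)=g\Psi_1(u)=g\Psi_2(u)=\Psi_2(u+1)$ on an open set. ∎

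**Lemma 3.2** (Rigidity). *For every $\eta>0$ there is $\ell$ with the following property. Let $\Psi_i$ be flat charts on $\Omega_i$, $i=1,2$, and let $\tau\in\mathbb C$. Let $\Omega$ be the convex set of $u$ with $D(u,\ell)\subset\Omega_1$ and $D(u+\tau,\ell)\subset\Omega_2$. Suppose $\Psi_1(a)=\Psi_2(a+\tau)$ for some $a\in\Omega$. Then $\Psi_1=\Psi_2\circ\Theta$ on $\Omega$, where $\Theta-\mathrm{id}$ extends to a $1$-periodic holomorphic function on the horizontal strip spanned by $\Omega$. On this strip, $|\Theta-\mathrm{id}-\tau|\le\eta$ and $|\Theta'-1|\le\eta$.*

*Proof.* Suppose $\Psi_1(u)=\Psi_2(u')$, with $u\in\Omega$ and $|u'-u-\tau|\le1$. Then also $\Psi_1(u+1)=\Psi_2(u'+1)$, and Koebe's theorem gives $\Psi_1'(u)/\Psi_2'(u')=1+O(1/\ell)$. So for an absolute $c>0$, the map $\Theta=\Psi_2^{-1}\Psi_1$ is defined on $D(u,c\ell)$ and satisfies $|\Theta'-1|\le1/2$ there. It commutes with the unit translation.

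Follow a segment in $\Omega$ from $a$ for as long as $|\Theta-\mathrm{id}-\tau|\le1$. The function $\Theta-\mathrm{id}$ extends periodically to the strip spanned by the $c\ell/2$-neighborhood of the part traversed. Its derivative is bounded and has mean zero. Expanding in Fourier series, we see that its derivative and its oscillation are $O(e^{-\pi c\ell})$ on the strip spanned by that part. So the condition never fails. ∎

The next lemma is the usual construction of Fatou coordinates.

**Lemma 3.3** (Existence). *There are absolute constants $c,C>0$ such that the following holds. Let $\Omega\subset D(0,2)$ be a convex domain and $0<w\le1$. Let $G$ be holomorphic on the $w$-neighborhood of $\Omega$, with $|G(z)-z-e|\le\kappa|e|$, where $0<|e|\le cw$ and $\kappa\le cw^2$. Then there is a univalent map $\Phi$ on $\Omega$ with $\Phi\circ G=\Phi+e$ and $|\Phi-\mathrm{id}|\le C\kappa/w$.*

*Proof.* Assume $e>0$. Multiplying $G-\mathrm{id}-e$ by a cut-off function gives a diffeomorphism $\tilde G$ of $\mathbb C$. It equals $G$ on the $w/4$-neighborhood of $\Omega$ and $z+e$ outside the $w/2$-neighborhood, and $\|D\tilde G-I\|\le Ce\kappa/w$. Each orbit spends at most $C/e$ steps in the latter neighborhood. Therefore $h=\lim(\tilde G^n-ne)$ is a diffeomorphism with
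$$h\circ\tilde G=h+e,\qquad|h-\mathrm{id}|\le C\kappa,\qquad\|Dh-I\|\le C\kappa/w .$$

On the $w/8$-neighborhood of $\Omega$, the Beltrami coefficient of $h^{-1}$ is invariant under translation by $e$. Extend it periodically, and by zero on the remaining horizontal lines. Let $k$ be the quasiconformal solution fixing $0$ and $1$. Then $|k-\mathrm{id}|=O(\kappa/w)$ on bounded sets, and $k(z+e)=k(z)+e'$ with $e'/e=1+O(\kappa/w)$. Take $\Phi=(e/e')\,k\circ h$. ∎

### 3.2. Almost periods

**Proposition 3.4.** *Let $\Psi$ be a sequence of flat charts on disks $D(0,R)$ with $R\to\infty$. Suppose that $\Psi$ straightens $\mu$ and that $\Psi(0)\in J$. Then for any $L\ge1$ and $0<\eta<1$, eventually there is $N\ge1$ such that*
$$f^N\circ\Psi=\Psi\circ E\ \text{ on }D(0,L),\qquad|E-\mathrm{id}|\le\eta .$$

We call $N$ an *almost period*. By a diagonal argument we may let $L\to\infty$ and $\eta\to0$.

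*Proof.* Suppose not. Fix $K$ large in terms of $L$, $\eta$ and $d$. Constants $C$ will not depend on $K$. Put
$$F_n=f^n\circ\Psi,\qquad y_n=F_n(0),\qquad s_n=|F_n'(0)|.$$
Let $T$ be the last time at which $F_n$ is univalent on $D(0,K)$. It is finite because $y_0\in J$. We will show that univalence persists beyond $T$.

*Step 1: the orbit is separated.* For $n<n'\le T$ we have $|y_n-y_{n'}|\ge\frac\eta{10}\max(s_n,s_{n'})$. Otherwise Lemma 3.2 gives $F_{n'}=F_n\circ E$ on $D(0,L)$ with $|E-\mathrm{id}|\le\eta$. Then $n'-n$ is an almost period by Lemma 3.1. So the disks $D(y_n,\eta s_n/20)$, $n\le T$, are disjoint.

*Step 2: a summable sequence.* Let $\omega_n$ be the radius of univalence of $g$ at $y_n$, and put $a_n=s_n/\omega_n$. Since $gF_n(u)=F_n(u+1)$, we have $a_n\le C/K$ and $|g'(y_n)-1|\le C/K$ for $n\le T$. Hence Lemma 2.4 applies.

By Lemma 2.1, the boxes $(y_n,\omega_n)$ have at most $Cq$ distinct squares. By Step 1 and comparison of areas, each square contributes at most $C/\eta^2$ to $\sum_{n\le T}a_n^2$. So there is a residue class modulo $q$ on which
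$$\sum_{n\le T}a_n^2\le C/\eta^2 .$$
Split the times $n\le T$ of this class into at most $B=CK^6/\eta^2$ consecutive blocks. Each block is either a single time or has $\sum a_n^2\le K^{-6}$. Put $\delta=1/B$.

Let $Q_r=\{|\operatorname{Re}u|<r,\ |\operatorname{Im}u|<r\}$. Say that $F_n$ has property $P(r)$ if it separates distinct points of $Q_r$ at distance less than $r/4$. At the first time of the class, $P(10K)$ holds.

Let a block run from $n$ to $n'-q$, and let $10K-1\le r\le10K$. We claim that $P(r)$ for $F_n$ eventually implies $P(r-\delta)$ for $F_{n'}$. After the last block this gives univalence on $D(0,K)$ at a time greater than $T$, which is the desired contradiction.

*Step 3: blocks with $\sum a_t^2\le K^{-6}$.* Let $N_t$ and $S_t$ be the values at $0$ of the nonlinearity $F_t''/F_t'$ and of the Schwarzian derivative of $F_t$. The chain rule gives
$$N_{t+q}-N_t=O(a_t),\qquad S_{t+q}-S_t=O(a_t^2).$$
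Also, $N_{t+q}$ is the value of $F_t''/F_t'$ at $1$, and this function is $O(1/K)$ on $D(0,K/2)$. By Taylor's formula, its derivative at $0$ is $O(K^{-3})$. Hence $N_t^2=-2S_t+O(K^{-3})$. Along the block, $N_t^2$ therefore varies by $O(K^{-3})$, while $N_t$ moves in steps of size $O(K^{-3})$. So $N_t$ varies by $O(K^{-3/2})$.

We deduce by induction that each iterate $g^l$ with $n+lq\le n'$ is univalent, with distortion at most $2$, on
$$\Delta=D(y_n,K^{6/5}s_n).$$
Indeed, the earlier images of $\Delta$ lie in the disks $D(y_t,\omega_t/2)$. So, in units of $s_n$, the Schwarzian of $g^l$ is $O(K^{-6})$ on $\Delta$. Its nonlinearity at the center is $O(K^{-3/2})$. The nonlinearity is then $O(K^{-3/2})$ throughout $\Delta$, which proves the assertion.

It remains to see that $F_n(Q_{r-\delta})\subset\Delta$. On $\Delta$ we have $|g(z)-z|\le C(s_n+|z-y_n|/K)$. If $u,u+1\in Q_r$, then $P(r)$ and the Koebe $1/4$ theorem give
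$$\min\{1,\operatorname{dist}(u,\partial Q_r)\}\,|F_n'(u)|\le4\,|g(F_n(u))-F_n(u)| .$$
Integrate along rays from $0$, using $\log(1/\delta)\le K$. Gronwall's inequality yields $|F_n(u)-y_n|\le CKs_n$ whenever $u,u+1\in Q_{r-\delta}$. The rest of $F_n(Q_{r-\delta})$ lies in the image of this part under $g$. This proves the claim for such a block.

*Step 4: a single time $n$.* The times $t=n+10q+j$, $0\le j<q$, are at most $T$. By Step 1, the boxes $(y_t,s_t)$ have bounded multiplicity. Apply Lemma 2.2 with $V_{11q}$, and then Proposition 2.3 with $\Phi=F_n$ on $Q_r$. We obtain $j$ such that $F_{n+10q+j}$, normalized, converges on $Q_r$.

Equivalently, $G=F_{n+j}$, normalized, converges on $Q_r+10$. On $Q_r\cap(Q_r-1)$, the map $G$ separates points at distance less than $r/4$, because $f^{q-j}G(u)=F_n(u+1)$. By Koebe's theorem, $G\to\hat G$ on the whole rectangle $\mathcal R=Q_r\cup(Q_r+10)$.

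Suppose $\hat G(u)=\hat G(u')$, with $u,u'\in Q_r+1$ and $0<|u-u'|<r/4$. Applying $g^3$ before passing to the limit gives $\hat G(u+3)=\hat G(u'+3)$. After a perturbation, (2.1) provides a relation $A(z)=az+b$ taking $u+3$ to $u'+3$, with $a$ real. Exchanging $u$ and $u'$ if necessary, we have $|a|\le1$.

The relation holds on the convex set $\mathcal R\cap A^{-1}\mathcal R$, which contains $[u+3,u+4]$. Applying $g$ once more, we get
$$\hat G(A(z)+1)=\hat G(z+1)=\hat G(A(z)+a)\qquad\text{near }z=u+3.$$
So $\hat G$ has a period $t$ with $0<|t|<r/4$: namely $1-a$ if $a\ne1$, and $u'-u$ if $a=1$. By convexity $\hat G(t)=\hat G(0)$. This contradicts the separation property of $G$, by Hurwitz's theorem.

Hence $F_{n+q+j}=G(\cdot+1)$ eventually has property $P(r-\delta)$, and so does $F_{n+q}$. ∎

### 3.3. Absence of drift

**Lemma 3.5.** *Let $\Psi$ be a sequence of flat charts on the $L$-neighborhood of a segment $[0,\tau]$, where $L\to\infty$ and $|\operatorname{Re}\tau|\le1$. Suppose $f^N\Psi=\Psi E$ on $D(0,L)$, with $N\ge q$ and $E-\mathrm{id}\to0$ uniformly. If $f^m\Psi(0)=\Psi(\tau)$ for some $0\le m\le N$, then $\operatorname{Im}\tau\to0$.*

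*Proof.* For $j\le4N$, the map $\Psi_j=f^j\Psi$ is a flat chart on $D(0,L/2)$. We have $\Psi_{j+N}=\Psi_jE$, so indices can be reduced modulo $N$ at the cost of an error $o(1)$.

*Case 1: $\tau$ is bounded.* Suppose its limit is not real. By Lemma 3.2, $\Psi_m(u)=\Psi(u+\tau+o(1))$ for bounded $u$. Shift the index by $0$, $q$, $N-q$, $m$ or $N-m$. We find that for each $j\in[0,N)$ and $\sigma\in\{0,\pm1,\pm\tau\}$ there is $j'\in[0,N)$ with
$$\Psi_j(u+\sigma)=\Psi_{j'}(u+o(1)).$$
For a large fixed $\rho$ and some $c>0$, the five disks $D(\sigma,\rho)$ cover $\overline D(0,\rho+2c)$. So $\max_{j<N}|\Psi_j|$ has the same maximum on $\overline D(0,\rho+2c)$ as on $\overline D(0,\rho+c)$. This contradicts the maximum principle.

*Case 2: $|\operatorname{Im}\tau|\to\infty$.* We construct two cycles in the plane with non-zero intersection number. The first is
$$\beta=\sum_{0\le j<q}\Psi_j[0,\tau]-\sum_{0\le j<m}\Psi_j[0,1].$$
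Its boundary vanishes, because $\Psi_j(\tau)=\Psi_{j+m}(0)$ and $\Psi_j(1)=\Psi_{j+q}(0)$.

Let $b=-\frac12\pm i$, with the sign of $\operatorname{Im}\tau$. For $0\le j<N$, join $\Psi_j(b)$ to $\Psi_{j+q\bmod N}(b)$ by the $\Psi_j$-image of a segment $[b,b+1+o(1)]$. These arcs form a cycle $\gamma$.

The cycle $\gamma$ misses every arc $\Psi_j[0,1]$ with $j<2N$. Otherwise Lemma 3.2 gives $\Psi_k(0)=\Psi_j(\sigma)$ for some $k<N$ and some bounded $\sigma$ with $|\operatorname{Im}\sigma|\to1$. Applying $f^{2N-j}$ then contradicts Case 1. In particular, $\gamma$ misses the endpoints of all arcs of $\beta$.

For $j<q$, the map $\Psi_j$ is a flat chart on the $(L-1)$-neighborhood of $[0,\tau]$. By Lemma 3.2, wherever $\gamma$ meets $\Psi_j[0,\tau]$, its direction in this chart is $1+o(1)$. The segment $[0,\tau]$ is almost vertical. So all crossings of $\gamma$ and $\beta$ are transverse and have the same sign. There is at least one, in the chart $\Psi_0$. This is impossible in the plane. ∎

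## 4. Near-identity iterates

In this section we prove Lemma D.

### 4.1. Configurations

A point $z$ is *$\varepsilon$-good up to $r$* if, on every disk $D(z,r')$ with $r'\le r$, the field $\mu$ differs from some unimodular constant by at most $\varepsilon$ in mean. For $\varepsilon<1$ such a point lies in $J$. Suppose $\mu$ differs from a unimodular constant by $o(1)$ in mean on $D(z,2r)$. Then, by the Hardy–Littlewood maximal theorem, all points of $D(z,r)$ outside a set of relative measure $o(1)$ are $o(1)$-good up to $r$.

Let $x$ be non-periodic and write $x_j=f^j(x)$. Let $q_0$ satisfy $|x_j-x|\ge|x_{q_0}-x|$ for $1\le j\le q_0$. Define $q_{k+1}$, when it exists, as the least $j\ge1$ with
$$|x_j-x|\le0.6\,|x_{q_k}-x| .$$
By induction, $q_{k+1}>q_k$.

A *configuration* of level $k$, step $s$ and error $\varepsilon$ is a univalent map $\Psi$, defined on the $\sqrt s$-neighborhood of a closed triangle $T$, with the following properties.

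1. We have $x=\Psi(u_x)$ and $D(u_x,1/4)\subset T\subset D(0,3/2)$.
2. We have $f^{q_k}\Psi(u)=\Psi(u+e)$, where $|e|=s$.
3. The time $q_{k+1}$ exists, and $f^{q_{k+1}}$ is univalent on the image of $\Psi$.
4. The point $x$ and the images of the three vertices are $\varepsilon$-good up to the diameter of the image of $\Psi$.

### 4.2. Going down one level

**Proposition 4.1.** *If $s$ and $\varepsilon$ are small enough, a configuration $\Psi$ of level $k$ gives rise to $\Psi'=\Psi\circ\Phi^{-1}$, where $|\Phi-\mathrm{id}|\le s$. It satisfies (2)–(4) at level $k+1$, with the same error and with step at most $0.62s$. The vertices of the new triangle are the $\Phi$-images of the old ones.*

*Proof.* Take a sequence of configurations with $s,\varepsilon\to0$. Write $q=q_k$, $q'=q_{k+1}$, $g=f^q$ and $g'=f^{q'}$. Let $T(t)$ be the $t\sqrt s$-neighborhood of $T$. In Steps 1 and 2 we divide the coordinate by $e$. Then $\Psi$ is a flat chart for $g$, and the margin around $T$ is $W=s^{-1/2}\to\infty$.

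*Step 1: the displacement of $g'$.* By Lemma 3.2,
$$g'\Psi(u)=\Psi(u+\varphi(u))\qquad\text{on }T(0.99).$$
Here $\varphi\not\equiv0$ is $1$-periodic and holomorphic on the strip spanned by $T(0.99)$, and $|\varphi|\le0.6+o(1)$.

For $0<j<q'$, the map $f^j\Psi$ is also a flat chart. Lemma 3.2 transports its displacement to $u_x$, where the minimality of $q'$ applies. This gives the following.

**(4.1)** *If $0<j<q'$, $u\in T(0.98)$, $\tau$ is bounded and $f^j\Psi(u)=\Psi(u+\tau)$, then $|\tau|\ge1/2$.*

*Step 2: $\varphi$ does not grow.* The function $M(h)=\log\max_{\operatorname{Im}u=h}|\varphi(u)|$ is convex. Let $\nu(h)$ be its right derivative. We claim that $|\nu|\le\pi$ at all heights of $T(0.9)$.

Suppose $\nu>\pi$ at one of these heights; the case $\nu<-\pi$ is symmetric. Then $\nu>\pi$ at all greater heights. Let $a$ be the highest vertex. The part of $D(a,0.96W)$ at heights between $\operatorname{Im}a+0.91W$ and $\operatorname{Im}a+0.95W$ has area comparable to $W^2$. Tile it by squares of side $K$, where $K\to\infty$ sufficiently slowly. By (4), Koebe's theorem and averaging, on one of these squares $\Psi^*\mu$ is at $L^1$-distance $o(1)$ from a unimodular constant.

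Let $A\to\infty$ with $A^2=o(K)$. There is a height $h$, at most $2A^2$ above the center of this square, with
$$\nu\big(h+2A/\nu(h)\big)\le(1+1/A)\,\nu(h).$$
Otherwise, iterating $h\mapsto h+2A/\nu(h)$ would show that $\nu$ is unbounded on that range of heights.

Put $\nu=\nu(h)$. Let $u_0$ maximize $|\varphi|$ at height $h+A/\nu$, with real part within $1$ of the center of the square. The functions $e^{-\zeta}\varphi(u_0+i\zeta/\nu)/\varphi(u_0)$ equal $1$ at $0$ and have modulus at most $1+o(1)$ on compact sets. So they converge to $1$. Since $M\le0$, we also have $\lambda:=\nu|\varphi(u_0)|\le\nu e^{-0.03\nu W}\to0$.

Substitute $\zeta=-\xi+i\theta$ for a suitable $\theta\in[0,2\pi)$, and let $\Gamma$ be the chart $\Psi$ in the coordinate $\xi$. Then, locally uniformly in $\mathbb C$,
$$g'\Gamma(\xi)=\Gamma\big(\xi+\lambda e^{-\xi}(1+o(1))\big).$$
In the coordinate $Z=e^\xi$, the iterate $g'^{\lfloor t/\lambda\rfloor}$ therefore converges to $Z\mapsto Z+t$, as long as the segment from $Z$ to $Z+t$ avoids $0$. The same holds for local inverses. Put $\ell=\lfloor1/\lambda\rfloor$.

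For each integer $b$, the set $\Gamma(D(2\pi ib,1))$ eventually contains a critical value of $g'^\ell$. Otherwise the inverse branch that follows the flow near $2\pi ib+i/2$ extends univalently to this set. By Koebe's theorem these branches converge on the disk to a holomorphic function $H$ with $e^{H(\xi)}=e^\xi-1$. This is impossible at the center.

Among $b=1,\dots,d$, two of these critical values belong to the orbit of the same critical point. So one is mapped to the other by $f^j\circ g'^l$, with $0\le l\le\ell$ and $0\le j<q'$. The map $g'^l$ keeps the first point in a bounded part of the strip $|\operatorname{Im}\xi-2\pi b|\le1+o(1)$. Hence $j\neq0$, and $f^j$ moves a point by a bounded amount in the coordinate $\xi$. In the coordinate $u$ this amount is $O(1/\nu)$. By (4.1), $\nu$ is bounded.

It follows that $\Gamma$ straightens $\mu$. The limit $\xi\mapsto\log(e^\xi+1)$ of $g'^\ell$ must then preserve a constant line field, which it does not. This proves the claim.

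*Step 3: the new chart.* Let $h$ be a height of $T(0.85)$. Estimate the $n$th Fourier coefficient of $\varphi$ on the lines at heights $h\pm0.05W$, using $|\nu|\le\pi$. The non-constant terms add up to $O(e^{-cW})e^{M(h)}$ at height $h$.

Return to the original coordinate. On $T(0.85)$, the map $g'$ is given by
$$u\mapsto u+e'\big(1+O(e^{-cW})\big),\qquad0<|e'|\le0.62s.$$
Lemma 3.3 provides $\Phi$ on $T(0.82)$ conjugating it to translation by $e'$, with $|\Phi-\mathrm{id}|=o(s)$. The chart $\Psi'=\Psi\circ\Phi^{-1}$ is defined on $T(0.81)$. The $\sqrt{|e'|}$-neighborhood of the new triangle lies in $T(0.8)$. This proves (2) and (4).

*Step 4: the next return.* Let $\Psi_*(u)=\Psi'(\Phi(u_x)+e'u)$. This is a flat chart for $g'$, and it straightens $\mu$ by (4). Write $g(x)=\Psi_*(\tau)$. Then $|\tau|\ge3/2$, and $\Psi_*$ is defined on a disk about $0$ whose radius divided by $|\tau|$ tends to infinity.

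Let $l$ be the integer nearest to $\operatorname{Re}\tau$. Put $n=|q-lq'|$, which is positive because $0<q<q'$. Either $f^n=g\circ g'^{|l|}$ or $g\circ f^n=g'^l$. Since $|le'|\le2s$, the map $f^n$ is univalent on $\Psi'(T(0.8))$. Lemma 3.2 gives $g\Psi_*(u)=\Psi_*(u+\tau+o(1))$ for $|u|\le2|\tau|$. In both cases, therefore,
$$f^n(x)=\Psi_*(\tau'),\qquad\tau'=\pm(\tau-l)+o(1).$$

Let $N$ be an almost period given by Proposition 3.4, with $L\to\infty$ and $\eta\to0$. Write $N=l'q'+j$ with $0\le j<q'$. Suppose $l'\le|\tau|/10$. Then $f^j\Psi_*(l')=\Psi_*(o(1))$, so $j\ne0$. Lemma 3.2 gives $f^j(x)=\Psi_*(-l'+o(1))$, contradicting the minimality of $q'$. So $l'>|\tau|/10$, and hence $q'\le N$ and $n\le20N$.

Lemma 3.5, with the almost period $20N$, now gives $\operatorname{Im}\tau'\to0$. Thus $|x_n-x|\le(\frac12+o(1))|x_{q'}-x|$. So $q_{k+2}$ exists and is at most $n$. This proves (3). ∎

###  4.3. Proof of Lemma D

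Suppose there are disks $D(z,r)$ and iterates $f^N$ violating the lemma, with $\varepsilon_0\to0$. Choose a non-periodic $x\in D(z,r/4)$ that is $o(1)$-good up to $r/2$. Let $q_0$ minimize $|x_j-x|$ over $1\le j\le N$, and put $b=x_N-x=o(r)$.

The derivative of $f^N$ tends to $1$ on $D(x,r/2)$. So $f^N$ and $f^{q_0}$ are univalent there, and
$$f^{q_0}(x_N)-f^{q_0}(x)=f^N(x_{q_0})-x_{q_0}=b(1+o(1)).$$
By Koebe's theorem, $(f^{q_0})'\to1$ on $D(x,R|b|)$ for every fixed $R$. Lemma 3.3 then gives asymptotically affine flat charts for $f^{q_0}$, centered at $x$, with radii tending to infinity.

Fix a small step $s$. Proposition 3.4 shows that $q_1$ exists and that $f^{q_1}$ is univalent on the part of the chart of radius $10/s$. Since $x$ is good, we can choose three $o(1)$-good points that almost form an equilateral triangle about $x$, at distance $1/s$ from it in the chart. After rescaling, this is a configuration $\Psi_0$ of level $0$, with step $s$, arbitrarily small error and bounded image.

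Now iterate Proposition 4.1. The coordinate changes move points by at most $3s$ in total, so condition (1) persists at all levels. Moreover, every $f^{q_k}$ maps the fixed neighborhood $\Psi_0(D(u_x,1/10))$ of $x$ into the image of $\Psi_0$. As $q_k\to\infty$, all orbits in this neighborhood are bounded. This contradicts $x\in J$. ∎

## 5. No invariant line fields

### 5.1. Euclidean limits

Fix a Lebesgue point $y$ of $\mu$ with $|\mu(y)|=1$, whose orbit $y_n=f^n(y)$ avoids the critical points. Let $r_n$ be the largest radius such that $f^n$ has valence at most two on $D(y,r_n)$. This sequence is non-increasing, and it tends to zero because $y\in J$. Put
$$F_n(z)=\frac{f^n(y+r_nz)-y_n}{\rho_n},$$
where $\rho_n>0$ is chosen so that $\max_{|z|\le1/2}|F_n|=1$.

The maps $z\mapsto y+r_nz$ straighten $\mu$, and the $F_n$ have non-constant limits on the unit disk. It follows that $\rho_n\to0$, since otherwise $J$ would have full measure in some disk.

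Let $\mathcal E$ be the compact set of functions
$$a+be^{\lambda z}+b'e^{-\lambda z},\qquad\pi\le|\lambda|\le2\pi,$$
that vanish at $0$ and have maximum modulus one on $|z|\le1/2$.

**Lemma 5.1.** *Suppose $n\to\infty$ and the valence of $F_n$ is bounded on each compact set. Then $F_n\to\mathcal E$. Moreover, $r_{n-1}/r_n$ is bounded, and $F_{n'}\to\mathcal E$ whenever $n'\le n$ and $r_{n'}/r_n$ is bounded.*

*Proof.* The limit $\hat F$ is entire and non-constant. By (2.1), its relations form a group of maps $az+b$, with $a$ real, that is transitive on regular fibers. We have $|a|=1$, since otherwise $\hat F$ would be constant. The translations have rank at most one, since otherwise $\hat F$ would be bounded.

The quotient map is therefore $z$, $(z-z_0)^2$, $e^{\lambda z}$ or $\cosh(\lambda z+z_0)$. The map $\hat F$ is injective on the quotient, so it is an affine function of the quotient map or of its reciprocal. The largest disk about $0$ on which $\hat F$ has valence at most two is the unit disk. This excludes the first two cases and gives $\pi\le|\lambda|\le2\pi$.

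On any disk, the valence of $f^{n'}$ is at most that of $f^n$, which is at most $d$ times that of $f^{n-1}$. Elements of $\mathcal E$ have infinite valence. The remaining assertions follow. ∎

The $i$th *stage* is the interval of times $S_i=\{n:2^{-i-1}\le r_n<2^{-i}\}$, $i\ge0$. Put $m_i=|S_i|$. Call $i$ *$c$-dominant* if $m_i\ge1$ and $m_i\ge c\,m_{i'}$ for all $i'<i$. For some $c_0>0$ there are infinitely many $c_0$-dominant indices: take the records of $m_i$ if it is unbounded, and all non-empty stages otherwise.

**Proposition 5.2.** *Fix $c>0$, and let $i\to\infty$ through $c$-dominant indices. Then there is $j$ in the second half of $S_i$ such that $F_j\to\mathcal E$.*

*Proof.* The boxes $(y_j,\rho_j)$, $j\in S_i$, have bounded multiplicity. Otherwise, by compactness, there are $j<j'$ such that $f^j$ and $f^{j'}$, rescaled in the same way on $D(y,2^{-i-1})$, have the same non-constant limit. On the image of a small disk where this limit is nearly affine, $f^{j'-j}$ tends to the identity and $\mu$ is nearly constant. This contradicts Lemma D.

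For each $L\le i$, put $V^L=V_{m_{i-L}+\dots+m_i}$. By dominance, $|V^L|=O(m_i)$ for fixed $L$. Choose $j$ in the second half of $S_i$ by Lemma 2.2.

Fix $L$, and let $t$ be the last time with $r_t\ge2^{L-i}$. The map $\Phi(z)=f^t(y+r_jz)$ has valence at most two on $D(0,2^L)$, and $V_{j-t}\subset V^L$. By Proposition 2.3, $F_j$ converges on $D(0,2^L)$. As $L$ is arbitrary, Lemma 5.1 applies. ∎

### 5.2. Critical times

Let $C_0-1$ bound the constant term $a$ on $\mathcal E$. Call $n$ a *critical time*, for a critical point $\mathfrak c$ of $f$, if $|\mathfrak c-y_n|\le C_0\rho_n$.

**Lemma 5.3.** *There are a neighborhood $\mathcal U$ of $\mathcal E$ and constants $n_0,C_1$ such that the following holds. Let $I\subset[n_0,\infty)$ be an interval of times with $F_n\in\mathcal U$ for all $n\in I$.*

1. *Each stage contains at most three critical times of $I$. For $n\in I$ we have $r_n\le C_1r_{n+1}$. Every $[n,n']\subset I$ with $r_n\ge C_1r_{n'}$ contains at least $d$ critical times.*
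2. *Call $\tau<\tau'$ in $I$ a* repetition *if both times are critical for the same critical point and $r_\tau\le C_1^2r_{\tau'}$. If a repetition has length $\ell=\tau'-\tau$ and $\tau'+\ell\in I$, then $[\tau',\tau'+\ell]$ contains a repetition.*

*Proof.* Take a sequence of intervals on which $n\to\infty$ and $F_n\to\mathcal E$. At time $n$, use the normalized coordinate $(z-y_n)/\rho_n$. If $F_n\to\hat F=a+be^{\lambda z}+b'e^{-\lambda z}$, call $|\lambda|/r_n$ the *frequency* at time $n$. We make two observations.

(a) Suppose a critical point of local degree $k$ has normalized position tending to $w\in\mathbb C$ at time $n$. Since $\rho_n\to0$, the rescaled iterates $f^{n+1}$ converge to $(\hat F-w)^k$. By (2.1), the germ $A$ defined by $\hat F\circ A-w=e^{2\pi i/k}(\hat F-w)$ is affine. Comparing constant terms gives $w=a$. So $n$ is a critical time, and this step multiplies the frequency by $k$. If there is no such critical point, the step is asymptotically affine and the frequency is unchanged.

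(b) Suppose $n<n'$ and $r_n/r_{n'}$ is bounded. By the maximum principle, $f^{n'-n}$ converges in normalized coordinates to an entire function $p$. Comparing periods and growth shows that $p$ is a polynomial, whose degree is the ratio of the frequencies. A critical point of $p$ gives a critical point of $f$ at bounded normalized position at some intermediate time. So by (a), $p$ is affine if $[n,n')$ contains no critical time.

Thus, if $r_n/r_{n'}$ is bounded and $[n,n')$ contains $\beta$ critical times, the ratio of the frequencies lies between $2^\beta$ and $d^\beta$. It equals $r_n/r_{n'}$ up to a factor of two. This proves (1).

For (2), suppose first that $r_{\tau'}\ge C_1r_{\tau'+\ell}$. By (1), some subinterval of $[\tau',\tau'+\ell]$, over which $r_n$ changes by a factor at most $C_1^2$, contains $d$ critical times. There are at most $d-1$ critical points, so two of these times form a repetition.

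Now suppose $r_{\tau'}<C_1r_{\tau'+\ell}$, and let $\mathfrak c$ be the critical point of the given repetition. By (b), $f^\ell$ converges to a polynomial between times $\tau$ and $\tau'$. We must have $\rho_\tau=O(\rho_{\tau'})$. Otherwise $f^\ell$ would map a disk about $\mathfrak c$ containing $y_\tau$ into itself, whereas $y_\tau\in J$.

Since the limit polynomial is onto, there is $z$ with $f^\ell(z)=\mathfrak c$ and $|z-y_\tau|=O(\rho_\tau)$. Both $y_\tau$ and $y_{\tau'}$ are within $O(\rho_{\tau'})$ of $\mathfrak c$, so $|z-y_{\tau'}|=O(\rho_{\tau'})$. Apply (b) between times $\tau'$ and $\tau'+\ell$. It shows that $\mathfrak c=f^\ell(z)$ has bounded normalized position at time $\tau'+\ell$. By (a), the times $\tau'<\tau'+\ell$ form a repetition. ∎

### 5.3. Proofs of the main results

*Proof of Theorem A.* Let $i\to\infty$ through $c_0$-dominant indices, and choose $j\in S_i$ by Proposition 5.2. Let $I=[n_1,j]$ be the longest interval in $[n_0,\infty)$ ending at $j$ on which $F_n\in\mathcal U$. By Lemma 5.1, $r_{n_1}/r_j\to\infty$.

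By Lemma 5.3(1), there is a repetition $\tau<\tau'$ in $I$ with
$$r_{n_1}/2\ge r_\tau\ge r_{\tau'}\ge r_{n_1}/C .$$
Put $\ell=\tau'-\tau$. The interval $[\tau,\tau']$ meets a bounded number of stages. One of them, $S_{i'}$, has $m_{i'}\ge\ell/C$, and it lies entirely after $n_1$.

Apply Lemma 5.3(2) repeatedly. We obtain repetitions of length at most $\ell$ whose right endpoints increase by at most $\ell$ at a time, until they exceed $j-\ell$. So any $\ell$ consecutive times in $(\tau',j]$ include a critical time. The part of $S_i$ up to $j$ has at least $m_i/2$ elements and at most three critical times. Hence $m_i\le8\ell$. It follows that $i'$ is $c$-dominant, for a constant $c>0$ independent of $i$.

Suppose $n_1\to\infty$. Apply Proposition 5.2 to $i'$, and then Lemma 5.1. This gives $F_{n_1}\to\mathcal E$, so $r_{n_1-1}/r_{n_1}$ is bounded and $F_{n_1-1}\to\mathcal E$. This contradicts the maximality of $I$.

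So $n_1$ is bounded, and therefore $\ell$ is bounded. As $j\to\infty$, repetitions of bounded length occur at arbitrarily late times. Since $\rho_n\to0$, some critical point is periodic and is a limit of the points $y_n\in J$. But a periodic critical point lies in the Fatou set. This contradiction shows that $\mu$ does not exist. ∎

*Proof of Corollary B.* We use two results from [MSS83] and [MS98, §§6–7].

- Among monic centered polynomials of degree $d$, an open dense set consists of maps that have no neutral cycle and are quasiconformally conjugate to all nearby maps.
- For a polynomial without neutral cycles, the dimension of the space of quasiconformal deformations is at most the number of finite critical points in the Fatou set plus the number of ergodic invariant line fields on $J$.

For a map in this open dense set the dimension is $d-1$. By Theorem A, all $d-1$ critical points lie in the Fatou set. As there is no neutral cycle, Sullivan's classification of Fatou components shows that the map is hyperbolic. ∎

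*Proof of Corollary C.* The Beltrami coefficient $\nu$ of the conjugacy is invariant and vanishes outside $J$. If it were non-zero on a set of positive area, $\nu/|\nu|$ would define an invariant line field. So $\nu=0$ and the conjugacy is affine. ∎
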